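\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\newcommand{\eps}{\varepsilon}
\newcommand{\prob}{\operatorname{Prob}}
\newcommand{\av}{\operatorname{av}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\1}{{\sf 1}}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\DeltaD}{\Delta^{\rm d}}
\newcommand{\lambdaD}{\lambda^{\rm d}}
\newcommand{\tc}{\tau_{\rm c}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Onset of intermittency]{Sharp onset of intermittency in the weakly
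disordered parabolic Anderson model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the equation $\partial_tu=\kappa\Delta u+\xi u$ on $\Z^d$ with
$u(0,\cdot)=1$, a bounded i.i.d.\ potential $\xi$ and large $\kappa$. For
$d\ge5$ we show that homogenization gives way to intermittency abruptly, at
time $\exp\{(\tc+o(1))\kappa^{d/2}\}$, where $\tc$ is given by a variational
formula. Before this time, the solution is deterministic up to a factor $1+o(1)$
and the quenched path measure obeys an invariance principle. Afterwards, the
mass sits on a sparse set at an almost ballistic distance. The ground state of
the Anderson Hamiltonian on a torus passes from flat to localized at the same
threshold. In the critical dimension $d=4$ we find the threshold up to the
constant in the exponent. For $d\ge4$ and potentials with a bounded density, we
deduce Anderson localization up to a distance $\exp\{-c\kappa^{d/2}\}$ from the
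renormalized band edge. No perturbation expansion is used.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Model and main aim}

In \cite{BK01a,BK01b}, Biskup and K\"onig found the almost-sure long-time
behavior of the parabolic Anderson model with i.i.d.\ potentials bounded from
above. It is governed by remote islands of favorable potential. In $d=1$ deep
valleys can screen these islands off \cite{BK01b}, while in higher dimensions
they cannot. Here we ask \emph{when} the islands take over, and what the
solution does until then.

The model is the Cauchy problem
\begin{equation}\label{PAM}
\partial_tu(t,z)=\kappa\DeltaD u(t,z)+\xi(z)u(t,z),\qquad u(0,z)=1,
\qquad z\in\Z^d,
\end{equation}
where $\DeltaD f(z)=\sum_{y\sim z}[f(y)-f(z)]$ and $\xi$ is an i.i.d.\ field
with law $\prob$ and expectation $\langle\,\cdot\,\rangle$. Let $X$ be the
random walk with generator $\kappa\DeltaD$, started at $x$ under $\P_x$. By the
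Feynman-Kac formula, $u(t,0)$ normalizes the \emph{quenched path measure}
\begin{equation}\label{Qt}
\Q_t(dX)=\frac1{u(t,0)}\exp\Bigl\{\int_0^t\xi(X(s))\,ds\Bigr\}\,\P_0(dX).
\end{equation}
Intermittency means that $\Q_t$ concentrates on a few small regions. For fixed
$\kappa$ and $t\to\infty$ it has been studied in great detail; see \cite{K16}
for a survey and \cite{BKS18,DX20} for concentration on a single island.

The question of onset has a precise meaning when the disorder is weak. Up to a
change of time, this is the limit $\kappa\to\infty$. Two time scales have been
treated. In $d\ge3$, equations of this type homogenize at times $t$ of order
$\kappa$, see Bal \cite{B10}; the eigenvalues in boxes of side $\sqrt\kappa$
were analyzed by Biskup, Fukushima and K\"onig \cite{BFK16}. At the other end,
Merkl and W\"uthrich \cite{MW01,MW02} considered Brownian motion in a scaled
Poissonian potential, in the regime which corresponds to
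$\log t\sim\tau\kappa^{d/2}$. They computed $t^{-1}\log u(t,0)$ to leading order
and discovered that, in $d\ge4$, it equals the mean of the potential as long as
$\tau$ stays below a positive critical value. This determines $u(t,0)$ only up
to a factor $e^{o(t)}$, which cannot distinguish diffusion from localization on
wide and shallow islands. Two questions thus arise:
\begin{itemize}
\item Does homogenization persist beyond all powers of $\kappa$, up to times
that are exponential in $\kappa^{d/2}$?
\item If so, does it end exactly where intermittency begins, or is there an
intermediate phase?
\end{itemize}
For $d\ge5$ we prove that it persists and that there is no intermediate phase on
this scale. For $d=4$ we prove that diffusive behavior lasts for a time whose
logarithm is of exact order $\kappa^2$.

\subsection{Our assumptions}

Throughout the paper, $d\ge4$ and the following holds.

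\smallskip\noindent
{\bf Assumption (B).} {\it The variable $\xi(0)$ is not constant,
$\langle\xi(0)\rangle=0$ and $|\xi(0)|\le1$.}
\smallskip

Every bounded non-constant potential, in particular every bounded non-positive
one, is brought to this form by adding a constant and rescaling $t$ and
$\kappa$. No regularity of the distribution or of its upper tail is required.

\subsection{Main results}

The constant $\tc\in(0,\infty)$ and the function $\Lambda$ below depend only on
$d$ and the law of $\xi(0)$. They are defined in \eqref{tcdef}, and
$\Lambda(\tau)>0$ if and only if $\tau>\tc$. The number $E_\kappa$, the
\emph{renormalized band edge}, is non-random and tends to zero as
$\kappa\to\infty$. It is constructed in Lemma~\ref{edge} and does not depend on
$t$ or $\tau$. All limits are taken as $\kappa\to\infty$, and ``with high
probability'' means with $\prob$-probability tending to one.

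\begin{theorem}\label{main}
Let $d\ge5$ and let $t=t_\kappa\ge1$ satisfy
$\kappa^{-d/2}\log t\to\tau\in[0,\infty)$.
\begin{enumerate}
\item If $\tau<\tc$, then
\[
e^{-E_\kappa t}\,u(t,0)\longrightarrow1\qquad\text{in probability,}
\]
and the $\Q_t$-law of $(X(st)/\sqrt{2\kappa t})_{0\le s\le1}$ converges weakly,
in probability, to the law of standard Brownian motion.
\item If $\tau>\tc$, then $t^{-1}\log u(t,0)\to\Lambda(\tau)$ in probability.
There is a set $\Gamma$, depending on $\xi$, which with high probability
consists of $t^{o(1)}$ sites, all at distance $t^{1+o(1)}$ from the origin, and
for which $\Q_t(X(t)\in\Gamma)\to1$ in probability.
\end{enumerate}
\end{theorem}

Thus the displacement exponent jumps from $\frac12$ to $1$ at $\tc$. Behind this
is a transition of the ground state. Let
$\lambda_L=\lambda_L^{(1)}>\lambda_L^{(2)}\ge\dots$ be the eigenvalues of
$\kappa\DeltaD+\xi$ on the torus $\T=(\Z/L\Z)^d$, and let $\psi>0$ be the
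eigenfunction belonging to $\lambda_L$.

\begin{theorem}\label{ground}
Let $d\ge5$ and let $L=L_\kappa\ge\kappa$ satisfy
$\kappa^{-d/2}\log L\to\tau\in[0,\infty)$.
\begin{enumerate}
\item If $\tau<\tc$, there is a constant $C$ such that, with high probability,
\[
\max\psi\le C\min\psi\qquad\text{and}\qquad
|\lambda_L-E_\kappa|\le\kappa^3L^{-2}.
\]
For each $k$, the gap $\kappa^{-1}L^2(\lambda_L-\lambda_L^{(k)})$ converges in
probability to the $k$-th eigenvalue of $-\Delta$ on $\R^d/\Z^d$. Centered at
its median, $L^{d/2}\lambda_L$ converges in law to a centered Gaussian with
variance $\langle\xi(0)^2\rangle$.
\item If $\tau>\tc$, then $\lambda_L\to\Lambda(\tau)$ in probability and, with
high probability, $L^{o(1)}$ sites carry a fraction $1-o(1)$ of
$\sum_x\psi(x)^2$.
\end{enumerate}
\end{theorem}

Dimension four is critical. There we obtain the scale of the transition.

\begin{theorem}\label{four}
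Let $d=4$. Parts {\rm(2)} of Theorems~\ref{main} and~\ref{ground} remain true.
There are $\tau_0\in(0,\tc]$ and $C<\infty$ such that, if $t$ and $L$ are as in
those theorems with $\tau<\tau_0$, then with high probability
\begin{gather}
\sum_x|x|^2\,\Q_t(X(t)=x)\le C\kappa t,\qquad
\sum_x\Q_t(X(t)=x)^2\le C(\kappa t)^{-2},\label{fourpath}\\
\frac{\sum_x\psi(x)^4}{(\sum_x\psi(x)^2)^2}\le \frac C{L^{4}},\qquad
\lambda_L-\lambda^{(2)}_L\ge\frac{\kappa}{CL^2},\qquad
|\lambda_L-E_\kappa|\le\frac{\kappa^3}{L^{2}}.\label{fourspec}
\end{gather}
\end{theorem}

The estimates leading to these theorems also have a consequence in infinite
volume.

\begin{cor}\label{loc}
Let $d\ge4$ and suppose that $\xi(0)$ has a bounded density. There is $c>0$ such
that, for large $\kappa$, the spectrum of $\kappa\DeltaD+\xi$ on $\ell^2(\Z^d)$
above $E_\kappa+\exp\{-c\kappa^{d/2}\}$ is almost surely pure point, with
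exponentially decaying eigenfunctions.
\end{cor}

\begin{remark}
The main content of the theorems lies below the threshold. The limit
$\Lambda(\tau)$ and the positivity of $\tc$ are lattice versions of results in
\cite{MW01,MW02}, and parts (2) are proved by established methods.
\end{remark}

\begin{remark}
Localization near the band edge at weak disorder was proved by Aizenman
\cite{A94}, Klopp \cite{Kl02} and, for $d=3$, Elgart \cite{E09}. These results
stop at a distance from the edge which is a power of the coupling constant. In
Corollary~\ref{loc} the distance is smaller than every power, and it is measured
from an energy at which there are finite-volume states extended over
$\exp\{c\kappa^{d/2}\}$ lattice spacings.
\end{remark}

\begin{remark}
For white noise on the four-dimensional torus, the weak-coupling regime
corresponding to Theorem~\ref{four} has been studied by diagrammatic expansions
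in \cite{GR26,DS26}, with the aim of identifying Gaussian fluctuations. We do
not prove that one can take $\tau_0=\tc$. Nor do we treat $\tau=\tc$ or
unbounded potentials. In $d\le3$, formula \eqref{tcdef} gives $\tc=0$.
\end{remark}

Section~\ref{defs} introduces the objects we need and explains the idea of the
argument. The proofs are in Section~\ref{proofs}. Their new part is
Proposition~\ref{key}, which is proved in Subsection~\ref{flat}.

\section{Definitions and heuristics}\label{defs}

\subsection{Auxiliary objects}

We put $\alpha=\sqrt\kappa$ and $N=\alpha^d=\kappa^{d/2}$. The maximum norm, and
the distance it induces on $\T$, are written $|\cdot|$. Let
$Q_r(x)=\{y\in\Z^d\colon|y-x|\le r\}$ and $Q_r=Q_r(0)$. The average over a
finite set $Q$ is $\av_Q$. Positive constants $c,C$ may change from line to
line. They never depend on $\kappa$, $t$ or $L$, and $\kappa$ is always large.

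\subsubsection{Definition of $\tc$ and $\Lambda$}
Let $H(\ell)=\log\langle e^{\ell\xi(0)}\rangle$ and
$I(y)=\sup_{\ell\in\R}[\ell y-H(\ell)]$. The function $I$ is convex, finite near
$0$, and $I(0)=0$. By Hoeffding's lemma, $I(y)\ge y^2/2$. Let $\cK$ be the unit
ball of $L^\infty(\R^d)$ with the weak-$*$ topology, a compact metrizable space.
For $q\in\cK$ set
\[
\cL(q)=\int I(q(x))\,dx,\qquad
\lambda(q)=\sup\Bigl\{\int\bigl(qg^2-|\nabla g|^2\bigr)\colon
g\in C_{\rm c}^\infty(\R^d),\ \|g\|_2=1\Bigr\},
\]
and define
\begin{equation}\label{tcdef}
\tc=\frac1d\inf\{\cL(q)\colon\lambda(q)>0\},\qquad
\Lambda(\tau)=\sup\{\lambda(q)\colon\cL(q)\le d\tau\}.
\end{equation}
Taking for $q$ a small positive constant on a large ball shows $\tc<\infty$.
Since $d\ge4$, we have $\int|q|^{d/2}\le\int q^2\le2\cL(q)$, so the inequalities
of H\"older and Sobolev give $\tc>0$. By scaling,
\[
\Lambda(\tau)=\sup\Bigl\{\int\bigl(qg^2-\tau^{-2/d}|\nabla g|^2\bigr)\colon
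\cL(q)\le d,\ \|g\|_2=1\Bigr\},\qquad\tau>0.
\]
This is a finite convex function of $\tau^{-2/d}$. Hence $\Lambda$ is
continuous, vanishes on $[0,\tc]$ and increases strictly on $[\tc,\infty)$.
Moreover, $\lambda(q(\cdot/\rho))\le0$ whenever $\rho^d\cL(q)<d\tc$. Therefore
\begin{equation}\label{subcrit}
\cL(q)\le d\tau\quad\Longrightarrow\quad
\int qg^2\le(\tau/\tc)^{2/d}\int|\nabla g|^2,\qquad g\in H^1(\R^d).
\end{equation}

\subsubsection{Profiles and Dirichlet eigenvalues}
The \emph{profile} of $\xi$ at $x\in\Z^d$ is the element
$\xi^x=\xi(x+\lfloor\alpha\,\cdot\,\rfloor)$ of $\cK$. For
$f\in C_{\rm c}(\R^d)$ we have
$N^{-1}\log\langle\exp\{N\int f\xi^0\}\rangle\to\int H(f)$. By the abstract
G\"artner-Ellis theorem \cite[Section~4.6]{DZ98},
\begin{equation}\label{LDP}
\text{$\xi^0$ obeys a large deviation principle on $\cK$ with speed $N$ and
rate function $\cL$.}
\end{equation}

Let $\lambdaD(D)$ be the top Dirichlet eigenvalue of $\kappa\DeltaD+\xi$ in a
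finite set $D$, and let $\lambdaD_R(x)=\lambdaD(Q_{R\alpha}(x))$. Define
$\lambda_R(q)$ like $\lambda(q)$, with $g$ supported in $(-R,R)^d$. Then
$\lambda_R(q)\uparrow\lambda(q)$ as $R\to\infty$. By Rellich's theorem,
$\lambda_R$ is continuous on $\cK$, and
\begin{equation}\label{evconv}
\lambdaD_R(0)\to\lambda_R(q)\qquad\text{whenever $\xi^0\to q$ in $\cK$.}
\end{equation}
We also use the standard bound
\begin{equation}\label{IMS}
\lambdaD(D)\le\max_{x\in D}\lambdaD_R(x)+CR^{-2},\qquad R\ge1,
\end{equation}
cf.\ \cite{BK01a}. It is obtained by splitting a test function with a quadratic
partition of unity whose members have gradients $O(1/(R\alpha))$ and supports of
diameter at most $R\alpha$.

\subsubsection{Regular ground states}
We realize the potential on $\T$ by restricting $\xi$ to a box of side $L$
around the origin. Functions on $\T$ are regarded as periodic functions on
$\Z^d$. The periodic potential agrees with $\xi$ on $Q_{L/3}$, and \eqref{LDP}
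holds for it uniformly in $L\ge\kappa$. We write the ground state as
\[
\psi=e^h,\qquad\text{normalized by}\quad\av_\T h=0,
\]
and abbreviate $h_Q=\av_Qh$ and $h_r(x)=h_{Q_r(x)}$. We call $h$
\emph{$K$-regular} if
\[
\av_Q\,e^{8|h-h_Q|}\le K\qquad\text{for all cubes }Q\subset\Z^d.
\]
A bound on $\|h\|_\infty$ implies regularity, and only this case is needed for
$d\ge5$. In the rest of this subsection, constants depend only on $K$ and $d$.

If $Q'\subset Q$ are cubes of sides $r'\le r$, Jensen's inequality gives
\begin{equation}\label{nested}
e^{2|h_{Q'}-h_Q|}\le C(r/r')^{d/4}.
\end{equation}
For $\rho\ge1$ put $w_\rho(y)=e^{2(h(y)-h_\rho(y))}$. By \eqref{nested},
$w_\rho$ changes by a bounded factor when $\rho$ does. Covering $Q$ by cubes of
side about $\rho$, we also get
\begin{equation}\label{wbound}
w_\rho\le C\rho^{d/4},\qquad
\av_Q\,w_\rho^2\le C\quad\text{for cubes $Q$ of side at least $\rho$.}
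\end{equation}

Let $h,h'$ be $K$-regular and let $m=e^{h+h'}$, viewed also as a measure. Then
$m(Q)$ is comparable to $e^{h_Q+h'_Q}\#Q$, and so
\begin{equation}\label{volume}
c(r/r')^{3}\le m(Q)/m(Q')\le C(r/r')^{2d}
\end{equation}
for $Q'\subset Q$ as above. Furthermore $\av_Qm\cdot\av_Qm^{-1}\le C$, i.e., $m$
is a Muckenhoupt $A_2$ weight. Such weights satisfy the scale-invariant
Poincar\'e inequality \cite{FKS82}. It carries over to the lattice by
interpolation, because the values of $m$ at neighboring sites are comparable.

Now let $a_{xy}=a_{yx}$ be nearest-neighbor conductances comparable to $m(x)$,
and let $p_s(x,y)$ be the heat kernel, relative to $m$, of
\begin{equation}\label{gen}
\mathcal Af(x)=\frac1{m(x)}\sum_{y\sim x}a_{xy}[f(y)-f(x)].
\end{equation}
By Delmotte's theorem \cite{D99}, volume doubling and the Poincar\'e inequality
imply the parabolic Harnack inequality and Gaussian bounds. We need two
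consequences. First, solutions of $\partial_sf=\mathcal Af$ satisfy the
scale-invariant interior H\"older estimate with some exponent $\gamma>0$. Second,
\begin{equation}\label{heat}
c\,\1\{s\ge1,\ |x-y|\le\sqrt s\}\le m\bigl(Q_{\sqrt s}(y)\bigr)\,p_s(x,y)
\le Ce^{-c|x-y|/(1+\sqrt s)}.
\end{equation}

\subsection{Heuristic explanation}

A region of radius $r$ binds the walk if the average of $\xi$ over it exceeds a
multiple of $\kappa r^{-2}$. As $\xi$ is bounded, this requires
$r\gtrsim\sqrt\kappa$. Its probability is roughly $\exp\{-c\kappa^2r^{d-4}\}$.
For $d\ge5$ the cheapest binding regions are thus the smallest ones, and
optimizing over their shape gives the probability $e^{-d\tc N}$. By time $t$ the
walk can reach about $t^d$ sites. It therefore finds a first island when
$\log t\approx\tc N$. For $d=4$ all radii are about equally expensive.

To prove that nothing happens earlier, one has to control energies to precision
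$1/t$, which is beyond all orders of perturbation theory in $1/\kappa$. We avoid
computing them. Instead we compare two potentials whose ground states are both
\emph{assumed} to be flat. The difference $h'-h$ then solves a uniformly
elliptic equation, so the influence of $\xi(y)$ on $h(x)$ is at most
$C\kappa^{-1}|x-y|^{2-d}$. This is square summable when $d\ge5$. Hence local
averages of $h$ concentrate, and by translation invariance they all concentrate
at the same value. The oscillation of $h$ on the scale $\sqrt\kappa$ is bounded
by a deterministic argument, as long as no binding profile is present.

Consequently a flat ground state is, with overwhelming probability, flatter than
was assumed. If the potential is switched on continuously, starting from the
constant ground state, flatness can then never be lost. In $d=4$ the sum of the
squared influences diverges logarithmically, and we run the same argument with
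the BMO norm of $h$ in place of the maximum norm.

\section{Proofs}\label{proofs}

\subsection{The diffusive phase}

Everything below the threshold is derived from the following statement.

\begin{proposition}\label{key}
{\rm(a)} Let $d\ge5$ and $0<\tau<\tc$. There are $M,c,C$ such that, for
$\kappa\le L\le e^{\tau N}$, the event $\cG=\{\|h\|_\infty\le M\}$ satisfies
\begin{equation}\label{keyeq}
\prob(\cG^{\rm c})\le e^{-cN},\qquad
\langle h(0)^2\1_\cG\rangle\le C\kappa^{-2}.
\end{equation}
{\rm(b)} Let $d=4$. There are $\tau_0\in(0,\tc]$, $K$ and $c$ such that, for
$\kappa\le L\le e^{\tau_0N}$, the event $\cG=\{h\text{ is $K$-regular}\}$
satisfies $\prob(\cG^{\rm c})\le e^{-cN}$.
\end{proposition}

The same tools identify the band edge. Put $\tau_*=\tc$ for $d\ge5$ and
$\tau_*=\tau_0$ for $d=4$.

\begin{lemma}\label{edge}
There are numbers $E_\kappa\to0$ with the following property. For each
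$\tau\in(0,\tau_*)$ there is $c>0$ such that
\[
\prob\bigl(|\lambda_L-E_\kappa|>\kappa^3L^{-2}\bigr)\le e^{-cN},\qquad
\kappa\le L\le e^{\tau N}.
\]
\end{lemma}

Both claims are proved in Subsection~\ref{flat}.

\begin{proof}[Proof of Theorem~\ref{main}(1)]
Fix $\tau'\in(\tau,\tc)$ and let $L=\lfloor e^{\tau'N}\rfloor$, so that
$L\ge\kappa^4t$. The $\P_0$-probability of more than $L/4$ jumps by time $t$ is
at most $e^{-L}$, and the exponential in \eqref{Qt} lies in $[e^{-t},e^t]$. We
may therefore replace $\xi$ by the periodic potential.

Let $\P^\psi_x$ be the law of the walk on $\Z^d$ which jumps from $y$ to a
neighbor $z$ at rate $\kappa\psi(z)/\psi(y)$. On paths up to time $t$,
\begin{equation}\label{doob}
\exp\Bigl\{\int_0^t\xi(X(s))\,ds\Bigr\}\,d\P_0
=e^{\lambda_Lt}\,\frac{\psi(0)}{\psi(X(t))}\,d\P_0^\psi.
\end{equation}
Modulo $L$, this walk is reversible for the probability measure
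$\pi\propto\psi^2$. On $\cG$, this measure is comparable to the uniform one.
Hence, if $F(\xi,X)\ge0$ is invariant under joint translations of $\xi$ and $X$,
\begin{equation}\label{station}
\bigl\langle\1_\cG\,\E_0^\psi F\bigr\rangle
=\bigl\langle\1_\cG\av_{x\in\T}\E_x^\psi F\bigr\rangle
\le C\bigl\langle\1_\cG\,\E_\pi^\psi F\bigr\rangle .
\end{equation}
With \eqref{keyeq} this gives
\begin{equation}\label{hsmall}
\bigl\langle\1_\cG\,\E_0^\psi\,h(X(s)+e)^2\bigr\rangle\le C\kappa^{-2},\qquad
s\ge0,\ e\in\Z^d.
\end{equation}
So $\E_0^\psi|\psi(0)/\psi(X(t))-1|\to0$ in probability. By \eqref{doob},
$e^{-\lambda_Lt}u(t,0)\to1$, and the total variation distance between $\Q_t$ and
$\P_0^\psi$ on paths up to time $t$ tends to zero. Since $t\kappa^3L^{-2}\to0$,
Lemma~\ref{edge} allows us to replace $\lambda_L$ by $E_\kappa$.

It remains to prove the invariance principle under $\P_0^\psi$. With $e$ running
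over the $2d$ neighbors of the origin, let
$b(x)=\kappa\sum_ee\,\psi(x+e)/\psi(x)$. Then $X(s)-\int_0^sb(X(r))\,dr$ is a
martingale with unit jumps and predictable covariation
\[
\kappa\int_0^s\sum_ee\otimes e\,\frac{\psi(X(r)+e)}{\psi(X(r))}\,dr .
\]
By \eqref{hsmall}, this equals $2\kappa s\,{\rm Id}+o(\kappa t)$ in probability,
uniformly in $s\le t$. By the martingale central limit theorem, the rescaled
martingale converges to Brownian motion.

To bound the drift, let $f$ be a function on $\T$. Summation by parts gives
\[
\sum_{x\in\T}\psi(x)^2b_i(x)f(x)
=-\kappa\sum_{x\in\T}\bigl[\psi(x)\psi(x+e_i)-1\bigr]\bigl[f(x+e_i)-f(x)\bigr].
\]
On $\cG$ it follows that $\|b_i\|_{-1}^2\le C\kappa\av_\T h^2$, where
$\|\cdot\|_{-1}$ is the norm dual to the Dirichlet form of the walk in
$L^2(\pi)$. The Kipnis-Varadhan inequality \cite[Chapter~2]{KLO12} states that
\[
\E^\psi_\pi\sup_{s\le t}\Bigl|\int_0^sb_i(X(r))\,dr\Bigr|^2
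\le Ct\,\|b_i\|_{-1}^2 .
\]
By \eqref{station} and \eqref{keyeq}, the drift is $O(\sqrt{t/\kappa})$ in
probability. This is negligible against $\sqrt{\kappa t}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ground}(1)]
The first two claims are contained in Proposition~\ref{key} and
Lemma~\ref{edge}. The numbers $\kappa^{-1}(\lambda_L-\lambda_L^{(k)})$ are the
min-max values of the quotient
\begin{equation}\label{quot}
\sum_{\{x,y\}\colon x\sim y}\psi(x)\psi(y)[f(x)-f(y)]^2\Big/
\sum_x\psi(x)^2f(x)^2 .
\end{equation}
Rescale $\T$ to the unit torus. By \eqref{keyeq}, with high probability the
coefficients in \eqref{quot} are bounded above and below and tend to $1$ in
$L^2$. Trigonometric polynomials give the asserted upper bounds on the min-max
values. The interpolated eigenfunctions are then bounded in $H^1$, so along
subsequences they converge weakly in $H^1$ and strongly in $L^2$. The limits are
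orthonormal, and weak lower semicontinuity gives the lower bounds.

The function $\Phi(\xi)=\lambda_L-\av_\T\xi$ is convex on $[-1,1]^\T$, with
gradient $\pi-L^{-d}$. By \eqref{keyeq}, there is a set of high probability on
which this gradient has Euclidean norm at most $\kappa^{-1/2}L^{-d/2}$. The
supremum of the tangent planes of $\Phi$ over this set agrees with $\Phi$ there.
It is convex, with Lipschitz constant at most $\kappa^{-1/2}L^{-d/2}$. By the
convex Poincar\'e inequality \cite[Theorem~3.17]{BLM13}, its variance is at most
$C\kappa^{-1}L^{-d}$. Thus $\lambda_L=\av_\T\xi+{\rm const}+o(L^{-d/2})$ in
probability, and the central limit theorem finishes the proof.
\end{proof}

\begin{proof}[Proof of \eqref{fourpath} and \eqref{fourspec}]
Let $h$ be $K$-regular. The three bounds in \eqref{fourspec} follow,
respectively, from the definition of regularity, from the Poincar\'e inequality
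applied to \eqref{quot}, and from Lemma~\ref{edge}.

For \eqref{fourpath}, pass to the periodic potential with
$L=\lfloor e^{\tau_0N}\rfloor$ as before. This changes both sums by
$O(e^{-L/2})$. Take $m=\psi^2$ and $a_{xy}=\psi(x)\psi(y)$ in \eqref{gen}. By
\eqref{doob}, $\Q_t(X(t)=x)$ is proportional to $p_{\kappa t}(x,0)\psi(x)$. With
$r=\sqrt{\kappa t}$, the bounds \eqref{heat} and Jensen's inequality give
\[
\Q_t(X(t)=x)\le Cr^{-4}e^{-c|x|/r}e^{h(x)-h_r(0)} .
\]
By \eqref{nested}, the average of $e^{2(h-h_r(0))}$ over $Q_{jr}$ is at most
$Cj$ for $j\ge1$. Summing over the shells $Q_{jr}\setminus Q_{(j-1)r}$ yields
\eqref{fourpath}.
\end{proof}

\subsection{Flatness of the ground state}\label{flat}

We start with the comparison of two potentials. It assumes nothing about the
potentials on the segment between them, which matters because the set of
potentials with a regular ground state need not be convex.

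\begin{lemma}\label{compare}
Let $V,V'$ be potentials on $\T$. Let $\lambda,\lambda'$ be the top eigenvalues
and $e^h,e^{h'}$ the ground states of $\kappa\DeltaD+V$ and $\kappa\DeltaD+V'$.
Suppose that $h,h'$ are $K$-regular, and put $v=h'-h$. There is a kernel $k$
such that
\begin{equation}\label{repr}
v(x)-v(x')=\frac1\kappa\sum_{y\in\T}\bigl[k(x,y)-k(x',y)\bigr](V'-V)(y),
\end{equation}
and, with $\rho=1+|x-y|$ and $w'_\rho$ defined from $h'$,
\begin{align}
|k(x,y)|&\le C\rho^{2-d}(w_\rho+w'_\rho)(y),\label{k1}\\
|k(x,y)-k(x',y)|&\le C\Bigl(\frac{|x-x'|}\rho\Bigr)^\gamma
\rho^{2-d}(w_\rho+w'_\rho)(y)\qquad\text{if }|x-x'|\le\rho/4.\label{k2}
\end{align}
Moreover,
\begin{equation}\label{crude}
\|v\|_\infty\le CL^d\|V'-V\|_\infty,\qquad
|\lambda'-\lambda|\le\av_\T\bigl[(e^{2h}+e^{2h'})|V'-V|\bigr].
\end{equation}
The constants $C,\gamma>0$ depend only on $K$ and $d$.
\end{lemma}

\begin{proof}
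Write $\psi=e^h$, $\psi'=e^{h'}$ and $m=\psi\psi'$. For neighbors $x,y$, let
$a_{xy}$ be the logarithmic mean of $\psi(x)\psi'(y)$ and $\psi'(x)\psi(y)$. It
is symmetric in $x,y$, comparable to $m(x)$, and satisfies
\[
\psi(x)\psi'(y)-\psi'(x)\psi(y)=a_{xy}[v(y)-v(x)].
\]
Summed over $y\sim x$, the left-hand side gives
$\psi\DeltaD\psi'-\psi'\DeltaD\psi$ at $x$. The two eigenvalue equations
therefore yield, with $\mathcal A$ as in \eqref{gen},
\begin{equation}\label{linear}
-\kappa\mathcal Av=(V'-V)-(\lambda'-\lambda).
\end{equation}
Thus $\lambda'-\lambda$ is the $m$-average of $V'-V$ over $\T$. Since
$m(\T)\ge L^d$ by Jensen's inequality, the second bound in \eqref{crude}
follows.

Let $p_s^\T$ be the heat kernel of $\mathcal A$ on $\T$, and put
\[
G(x,y)=\int_0^\infty\bigl[p^\T_s(x,y)-m(\T)^{-1}\bigr]ds,\qquad
k(x,y)=G(x,y)m(y).
\]
As $\sum_yk(x,y)=0$, equation \eqref{linear} implies \eqref{repr}. For
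$s\le L^2$, summing over periods shows that $p_s^\T$ obeys the upper bound in
\eqref{heat}. For $s\ge L^2$, the Poincar\'e inequality on a period cell then
bounds the modulus of the integrand by $Ce^{-cs/L^2}/m(\T)$. Integrating with
the help of \eqref{volume}, we find
\begin{equation}\label{green}
|G(x,y)|\le\frac{C\rho^2}{m(Q_\rho(y))}.
\end{equation}
This gives \eqref{k1}, because
$m(y)/m(Q_\rho(y))\le C\rho^{-d}\sqrt{w_\rho(y)w'_\rho(y)}$.

For \eqref{k2} we may assume $\rho\ge4$. The function
$(s,z)\mapsto G(z,y)+s/m(\T)$ solves $\partial_sf=\mathcal Af$ in
$[0,\rho^2]\times Q_{\rho/2}(x)$, and is bounded there by a multiple of the
right-hand side of \eqref{green}. The interior H\"older estimate gives
\eqref{k2}. Finally, $|k|\le C$ by \eqref{wbound}, and $\av_\T v=0$. Hence
\eqref{repr} implies the first bound in \eqref{crude}.
\end{proof}

Next we need concentration for functions that are controlled only on an event.
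The following lemma is a two-sided form of Talagrand's inequality \cite{T95}. We
include its proof, which uses the coupling of Marton \cite{M96}.

\begin{lemma}\label{conc}
Let $\cG\subset[-1,1]^\T$ have positive probability. Let $f$ and $c_y\ge0$,
$y\in\T$, be measurable functions on $\cG$ with $\sum_yc_y^2\le\sigma^2$ and
\[
|f(\xi)-f(\xi')|\le\sum_y\bigl[c_y(\xi)+c_y(\xi')\bigr]\1\{\xi(y)\ne\xi'(y)\},
\qquad\xi,\xi'\in\cG.
\]
If $\mu$ is a median of $f$ under $\prob(\,\cdot\mid\cG)$, then
\[
\prob\bigl(\cG\cap\{|f-\mu|\ge\delta\}\bigr)\le2e^{-\delta^2/(64\sigma^2)},
\qquad\delta>0.
\]
\end{lemma}

\begin{proof}
Let $A=\cG\cap\{f\ge\mu+\delta\}$ and $B=\cG\cap\{f\le\mu\}$. We have
$\prob(A)\le\prob(B)$ and may assume $\prob(A)>0$. Enumerate the sites. We sample
$\xi$ from $\prob(\,\cdot\mid A)$ and $\xi'$ from $\prob(\,\cdot\mid B)$ one
coordinate at a time, each time coupling the two conditional laws maximally. Let
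$p_i,p_i'$ be the densities of these laws at step $i$ relative to the law of
$\xi(0)$, and write $\mathsf P,\mathsf E$ for the coupling.

Given $\xi_1,\dots,\xi_i$, the later coordinates of $\xi$ are independent of
$\xi'_1,\dots,\xi'_i$. Hence
$\mathsf P(\xi_i\ne\xi_i'\mid\xi,\xi_1',\dots,\xi'_{i-1})=(1-p_i'/p_i)_+(\xi_i)$.
With integrals taken over the law of $\xi(0)$, Jensen's inequality gives
\begin{align*}
\mathsf E\bigl[\mathsf P(\xi_i\ne\xi'_i\mid\xi)^2\bigr]
&\le\mathsf E\int\frac{(p_i-p'_i)_+^2}{p_i}
\le4\,\mathsf E\int\bigl(\sqrt{p_i}-\sqrt{p'_i}\bigr)^2\\
&\le8\,\mathsf E\int\bigl(p_i\log p_i+p'_i\log p'_i\bigr),
\end{align*}
where we used $\int(\sqrt p-1)^2\le\int p\log p$. By the chain rule for relative
entropy, the sum over $i$ is at most $8D$ with $D=-\log[\prob(A)\prob(B)]$. The
same holds with $\xi$ and $\xi'$ exchanged. By the Cauchy-Schwarz inequality,
\[
\delta\le\mathsf E[f(\xi)-f(\xi')]\le2\sigma\sqrt{8D}.
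\]
Thus $\prob(A)^2\le e^{-D}\le e^{-\delta^2/(32\sigma^2)}$. The same argument
applies to $-f$.
\end{proof}

The exact value of $\tc$ enters only through the following global Harnack
inequality.

\begin{lemma}\label{harnack}
Let $d\ge5$ and $\tau'<\tc$. There is $C_{\rm H}$ with the following property.
If $q\in\cK$ has $\cL(q)\le d\tau'$, and $\Psi$ is a weak solution of
$\Delta\Psi+q\Psi=0$ on $\R^d$ which is bounded away from $0$ and $\infty$, then
$\sup\Psi\le C_{\rm H}\inf\Psi$.
\end{lemma}

\begin{proof}
All constants in this proof are independent of $q$ and $\Psi$. We have $|q|\le1$
and $\|q\|_2^2\le2d\tc$, and $\Psi$ is $C^1$. As $d\ge5$, the Newton kernel is
square integrable at infinity, so $(-\Delta)^{-1}(q\Psi)$ is continuous and
vanishes at infinity. By Liouville's theorem we may normalize $\Psi$ so that
\begin{equation}\label{integral}
\Psi=1+(-\Delta)^{-1}(q\Psi).
\end{equation}

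Let $z=(\Psi-2)_+$, which has compact support, and put
\[
f=z^{d/(d-4)}\wedge z,\qquad g=z^{(d-2)/(d-4)}\wedge z,\qquad
D=\int\nabla f\cdot\nabla\Psi=\int q\Psi f .
\]
Considering $z\le1$ and $z\ge1$ separately, one checks that
\[
D\ge\|\nabla(z-1)_+\|_2^2,\qquad D\ge c\|\nabla g\|_2^2,\qquad
|\Psi f-(z-1)_+^2|\le4f,\qquad f\le g^{d/(d-2)}.
\]
Let $\theta=(\tau'/\tc)^{2/d}<1$. Applying \eqref{subcrit} to $(z-1)_+$ gives
$(1-\theta)D\le4\|q\|_2\|f\|_2$. With $2^*=2d/(d-2)$, Sobolev's inequality now
yields
\[
\|g\|_{2^*}^2\le C\|g\|_{2^*}^{d/(d-2)} .
\]
Since $d/(d-2)<2$, we get $\|g\|_{2^*}\le C$. Hence $\{\Psi\ge3\}$ has measure
at most $C$, and every point is within distance $C$ of a point where $\Psi<3$.
The local Harnack inequality for potentials bounded by one gives
$\sup\Psi\le C$.

By \eqref{integral} and the Hardy-Littlewood-Sobolev inequality, it follows that
$\|\Psi-1\|_{2d/(d-4)}\le C\|q\Psi\|_2\le C$. So $\{\Psi\le\frac12\}$ has
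measure at most $C$, and the same reasoning gives $\inf\Psi\ge c$.
\end{proof}

Here is the lattice version. It is essential that $M_0$ depends on neither $M$
nor $A$.

\begin{lemma}\label{local}
Let $d\ge5$, $\tau'<\tc$ and $M_0=2+\log C_{\rm H}$. For all $M,A\ge1$ there is
an open set $\cU\subset\cK$ containing $\{\cL\le d\tau'\}$ such that the
following holds for large $\kappa$. Suppose that $\psi=e^h$ solves
$\kappa\DeltaD\psi+s\xi\psi=\lambda\psi$ on $\Z^d$, with $s\in[0,1]$,
$|\lambda|\le1$ and $\|h\|_\infty\le M$. If $\xi^x\in\cU$ and
$|h_{A\alpha}(x)|\le1$, then $|h(x)|\le M_0$.
\end{lemma}

\begin{proof}
Suppose not. By compactness there are counterexamples with $x=0$ along which
$\kappa\to\infty$, $s\to s_*$, $\lambda\to\lambda_*$ and $\xi^0\to q$, where
$\cL(q)\le d\tau'$. Since $\psi$ is bounded and $|\DeltaD\psi|\le C/\kappa$, the
discrete gradient estimate on cubes of radius $\alpha$ gives
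$|\psi(y)-\psi(z)|\le C/\alpha$ for $y\sim z$. Along a subsequence,
$\psi(\lfloor\alpha\,\cdot\,\rfloor)$ thus converges locally uniformly to a
function $\Psi$ with values in $[e^{-M},e^M]$. It solves
$\Delta\Psi+s_*q\Psi=\lambda_*\Psi$ weakly.

Testing this equation with a smooth cutoff at radius $R$, and using $q\in L^2$,
we get $|\lambda_*|R^d\le C(R^{d-2}+R^{d/2})$. So $\lambda_*=0$. By convexity,
$\cL(s_*q)\le d\tau'$, and Lemma~\ref{harnack} applies. The average of
$\log\Psi$ over $[-A,A]^d$ lies in $[-1,1]$. Hence
$|\log\Psi(0)|\le1+\log C_{\rm H}<M_0$, a contradiction.
\end{proof}

We now switch on the potential. For $s\in[0,1]$, let $e^{h^s}$ be the ground
state of $\kappa\DeltaD+s\xi$ on $\T$, with $\av_\T h^s=0$. Then $h^0=0$ and
$h^1=h$, and $s\mapsto h^s$ is continuous because the top eigenvalue is simple.
Let $S=[0,1]\cap L^{-d-1}\Z$. Continuity arguments along such a grid are familiar
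from the local laws of random matrix theory \cite{ESY09}, and bounding
influences by Green functions is a basic device of quantitative homogenization
\cite{GO11}.

\begin{proof}[Proof of Proposition~\ref{key}(a)]
Fix $\tau'\in(\tau,\tc)$, take $M_0$ from Lemma~\ref{local}, and put $M=M_0+1$
and $\cG_s=\{\|h^s\|_\infty\le M\}$. Let $0\le r\le L/3$. Apply
Lemma~\ref{compare} to $V=s\xi$ and $V'=s\xi'$ with $\xi,\xi'\in\cG_s$. Average
\eqref{repr} over the first point in $Q_r(x)$ and over the second in $\T$. By
\eqref{k1}, the function $f=h^s_r(x)$ satisfies the hypothesis of
Lemma~\ref{conc} on $\cG_s$, with
\begin{equation}\label{weights}
c_y=\frac C\kappa(1+r+|x-y|)^{2-d},\qquad\sigma^2=C\kappa^{-2}(1+r)^{4-d}.
\end{equation}
The event $\cG_s$ is translation invariant, so the median can be chosen
independent of $x$.

Take $r=A\alpha$, so that $\sigma^2\le CA^{4-d}/N$. The numbers $h^s_r(x)$,
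$x\in\T$, have average zero. If they are all within $\frac14$ of their common
median, they are all bounded by $\frac12$ in modulus. Therefore
\begin{equation}\label{event1}
\prob\Bigl(\exists s\in S\colon\ \cG_s\text{ holds and }
\max_x|h^s_{A\alpha}(x)|>\tfrac12\Bigr)\le4L^{2d+1}e^{-cA^{d-4}N}.
\end{equation}
Here $c$ does not depend on $A$. We fix $A$ so large that the right-hand side is
at most $e^{-N}$. With $\cU$ as in Lemma~\ref{local} for these $M$ and $A$,
\eqref{LDP} gives
\begin{equation}\label{event2}
\prob\bigl(\exists x\in\T\colon\xi^x\notin\cU\bigr)
\le L^de^{-(d\tau'-o(1))N}\le e^{-cN}.
\end{equation}

Suppose that neither of the events in \eqref{event1} and \eqref{event2} occurs,
but $\|h^1\|_\infty>M$. Let $s_*$ be the first $s$ with $\|h^s\|_\infty=M$, and
let $s$ be the largest point of $S$ not exceeding $s_*$. Both $\cG_s$ and
$\cG_{s_*}$ hold, so $\|h^{s_*}-h^s\|_\infty\le C/L$ by \eqref{crude}. Hence
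$|h^{s_*}_{A\alpha}(x)|\le1$ for all $x$. The top eigenvalue lies in $[-1,1]$,
so Lemma~\ref{local} gives $\|h^{s_*}\|_\infty\le M_0<M$. This contradiction
proves the first bound in \eqref{keyeq}.

For the second, use \eqref{weights} with $r=0$ and $s=1$. Integrating the tail
bound of Lemma~\ref{conc} gives
$\langle(h(x)-\mu)^2\1_\cG\rangle\le C\kappa^{-2}$. It remains to note that
$\av_\T h^2\le\av_\T(h-\mu)^2$ and to use translation invariance.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{key}(b)]
For a cube $Q$ of side $r\le L$, put
\[
Y_Q(h)=\av_{x\in Q}\av_{x'\in Q}|h(x)-h(x')|,\qquad\|h\|_*=\max_QY_Q(h).
\]
Up to periodicity there are at most $L^5$ such cubes. The mean oscillation of a
periodic function on larger cubes is at most $C\|h\|_*$. By the John-Nirenberg
inequality, there are absolute constants $\eps_0$ and $K$ such that
$\|h\|_*\le\eps_0$ implies that $h$ is $K$-regular. This time let
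$\cG_s=\{\|h^s\|_*\le\eps_0\}$. We claim that, for small $\tau_0$,
\begin{equation}\label{step}
\prob(\cG_s)\ge\tfrac12\quad\Longrightarrow\quad
\prob\bigl(\cG_s\cap\{\|h^s\|_*>\eps_0/2\}\bigr)\le2L^5e^{-c\kappa^2},
\end{equation}
with $c$ independent of $\tau_0$. We apply Lemmas~\ref{compare} and~\ref{conc}
on $\cG_s$ twice.

First let $f=h^s(x)$. By \eqref{wbound}, each dyadic annulus around $x$
contributes at most $C$ to $\sum_y\rho^{-4}w_\rho(y)^2$, where $\rho=1+|x-y|$.
Averaging \eqref{repr} over $x'\in\T$ and using \eqref{k1}, we may thus take
$\sigma^2=C\kappa^{-2}\log L\le C\tau_0$. The median does not depend on $x$, and
so $\langle Y_Q(h^s)\1_{\cG_s}\rangle\le C\sqrt{\tau_0}$. If
$\prob(\cG_s)\ge\frac12$ and $\tau_0$ is small, the conditional median of each
$Y_Q(h^s)$ is therefore at most $\eps_0/4$.

Next let $f=Y_Q(h^s)$. We have $|Y_Q(h')-Y_Q(h)|\le Y_Q(h'-h)$. Let
$\rho_y=1+\operatorname{dist}(y,Q)$ on $\T$. Using \eqref{k2} for distant $y$
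and \eqref{k1} for the others, we may take
\[
c_y=\frac C\kappa\times
\begin{cases}
(r/\rho_y)^\gamma\rho_y^{-2}\,w_{\rho_y}(y)&\text{if }\rho_y\ge4r,\\[1mm]
\sum_{j\ge0\colon2^j\le10r}\,4^jr^{-4}\,w_{2^j}(y)&\text{if }\rho_y<4r.
\end{cases}
\]
By \eqref{wbound}, the first expression has $\ell^2$-norm at most
$C2^{-\gamma i}$ on the set where $2^ir\le\rho_y<2^{i+1}r$. The $j$-th term of
the second has $\ell^2$-norm at most $C4^jr^{-2}$. Both bounds have bounded
sums, so now $\sigma=C/\kappa$, without a logarithm. Lemma~\ref{conc} with
$\delta=\eps_0/4$ and a union bound over $Q$ prove \eqref{step}.

If $\|h^s\|_*\le\eps_0/2$, then $\cG_{s'}$ holds for $s\le s'\le s+L^{-5}$.
Indeed, at a first $s'$ with $\|h^{s'}\|_*=\eps_0$, \eqref{crude} would give
$\|h^{s'}-h^s\|_\infty\le C/L$, which is impossible. Decrease $\tau_0$ so that
$2L^{10}e^{-c\kappa^2}\le e^{-c\kappa^2/2}$. Starting from $h^0=0$, induction
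along $S$ with \eqref{step} shows that
\[
\prob\bigl(\|h^s\|_*>\eps_0/2\bigr)\le2jL^5e^{-c\kappa^2},\qquad s=jL^{-5}\in S.
\]
The case $s=1$ is the assertion, since $N=\kappa^2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{edge}]
Let $L\le L'$ and suppose that the ground state $\psi$ on the torus of side $L'$
has a $K$-regular logarithm. Let $\eta$ be a cutoff which equals one on
$Q_{L/8}$, is supported in $Q_{L/4}$ and has gradient $O(1/L)$. The test
function $\eta\psi$, together with \eqref{quot} and \eqref{volume}, gives
\begin{equation}\label{sandwich}
\lambdaD(Q_{L/4})\le\lambda_{L'}\le\lambdaD(Q_{L/4})+C(K)\kappa L^{-2}.
\end{equation}
By Proposition~\ref{key} and a diagonal argument, we can choose $L'_\kappa$ and
$K_\kappa$ such that $N^{-1}\log L'_\kappa\to\tau_*$, $C(K_\kappa)\le\kappa$,
and $K_\kappa$-regularity holds with high probability on the torus of side
$L'_\kappa$. Let $E_\kappa$ be a median of $\lambda_{L'_\kappa}$.

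Now let $\kappa\le L\le e^{\tau N}$. Using \eqref{sandwich} with $L'=L$ and with
$L'=L'_\kappa$, we get $|\lambda_L-\lambda_{L'_\kappa}|\le\kappa^2L^{-2}$ with
high probability. By \eqref{crude}, Lemma~\ref{conc} applies to $f=\lambda_L$ on
$\cG$ with $\sigma=CL^{-d/2}$. So there is a number $\mu$ with
\[
\prob\bigl(|\lambda_L-\mu|\ge\kappa^2L^{-2}\bigr)
\le\prob(\cG^{\rm c})+2e^{-c\kappa^4L^{d-4}}\le e^{-cN}.
\]
Since $E_\kappa$ is a median, the last two statements imply
$|\mu-E_\kappa|\le2\kappa^2L^{-2}$. This proves the bound.

To see that $E_\kappa\to0$, take $L=\kappa^2$. We have $\lambda_L\ge\av_\T\xi$,
which tends to zero in probability. By \eqref{LDP}, with high probability all
profiles lie in any given neighborhood of $q=0$. Hence $\lambda_L\le o(1)$ by
\eqref{evconv} and \eqref{IMS}.
\end{proof}

\subsection{The intermittent phase}

Here $d\ge4$ and $\tau>\tc$. The first step follows the pattern of
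\cite{BK01a,BK01b,MW02}. By \eqref{LDP}, \eqref{evconv} and the strict
monotonicity of $\Lambda$,
\begin{equation}\label{up}
\prob\bigl(\lambdaD_R(0)\ge\Lambda(\tau')\bigr)\le e^{-(d\tau'-o(1))N},\qquad
\tau'>\tc,\ R\ge1.
\end{equation}
Conversely, given $\tau',\eps>0$, choose $q$ and $R$ with $\cL(q)\le d\tau'$ and
$\lambda_R(q)>\Lambda(\tau')-\eps$. The lower bound in \eqref{LDP} gives
\begin{equation}\label{low}
\prob\bigl(\lambdaD_R(0)>\Lambda(\tau')-\eps\bigr)\ge e^{-(d\tau'+o(1))N}.
\end{equation}

\begin{proof}[Pro\textrm{}of of Theorems~\ref{main}(2) and~\ref{ground}(2) for $d\ge4$]
All statements hold with high probability, and $0<\eps<(\tau-\tc)/2$. As before,
we may discard the paths which leave $B=Q_{\kappa^4t}$ by time $t$. Note that
$\#B=e^{(d\tau+o(1))N}$.

By \eqref{up} and \eqref{IMS}, $\lambdaD(B)\le\Lambda(\tau+\eps)+CR^{-2}$. The
paths staying in $B$ contribute at most $\#B\,e^{t\lambdaD(B)}$ to $u(t,0)$. By
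\eqref{low} and independence, there is a box of radius $R\alpha$ within distance
$e^{(\tau-\eps)N}$ of the origin whose eigenvalue $\lambda$ exceeds
$\Lambda(\tau-2\eps)-\eps$. Let $x$ be a maximum point of its eigenfunction and
$n=\|x\|_1$. Moving to $x$ along a shortest path in time $n$ has weight at least
$e^{-C\kappa n}=e^{-o(t)}$, and $u(t-n,x)\ge e^{(t-n)\lambda}$. As $\Lambda$ is
continuous, $t^{-1}\log u(t,0)\to\Lambda(\tau)$.

Next put $3\eta=\Lambda(\tau)-\Lambda(\tau-\eps)>0$, take $R$ so large that the
error in \eqref{IMS} is at most $\eta$, and let
\[
\Gamma_0=\{x\in B\colon\lambdaD_R(x)\ge\Lambda(\tau-\eps)\}.
\]
By \eqref{up}, $\#\Gamma_0\le e^{2d\eps N}$, and $\Gamma_0$ has no point within
distance $e^{(\tau-2\eps)N}$ of the origin. By \eqref{IMS},
$\lambdaD(B\setminus\Gamma_0)\le\Lambda(\tau)-2\eta$. Let $T=N^2$ and let
$\Gamma$ be the $\kappa^2T$-neighborhood of $\Gamma_0$. A path of duration $T$
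in $B$ with an endpoint outside $\Gamma$ either avoids $\Gamma_0$ or makes more
than $\kappa^2T$ jumps. From any starting point, the Feynman-Kac weight of all
such paths is thus at most
\begin{equation}\label{avoid}
2\,\#B\,e^{T(\Lambda(\tau)-2\eta)}.
\end{equation}

Let $\nu(s)$ be the $\ell^2$-norm at time $s$ of the solution of the equation in
$B$, with zero boundary values and initial datum $\delta_0$. The total mass of
this solution lies between $\nu(s)$ and $\#B\,\nu(s)$. By the spectral theorem,
$\nu$ is log-convex, and $\nu(0)=1$. Hence
\[
\nu(t-T)/\nu(t)\le\nu(t)^{-T/t}\le e^{-T(\Lambda(\tau)-\eta)}.
\]
The Markov property at time $t-T$ and \eqref{avoid} now give
\[
\Q_t(X(t)\notin\Gamma)\le2(\#B)^2e^{-\eta T}+o(1)=o(1).
\]
Letting $\eps\downarrow0$ slowly with $\kappa$ proves Theorem~\ref{main}(2).

With $\T$ in place of $B$, the same estimates give $\lambda_L\to\Lambda(\tau)$.
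For $x\notin\Gamma$, the identity
$\psi(x)=e^{-\lambda_LT}\,\E_x[\exp\{\int_0^T\xi(X(s))ds\}\psi(X(T))]$ and
\eqref{avoid} give $\psi(x)\le e^{-\eta T}\max\psi$. Since $L^de^{-2\eta T}\to0$,
Theorem~\ref{ground}(2) follows. This also completes the proof of
Theorem~\ref{four}.
\end{proof}

\subsection{Localization in infinite volume}

\begin{proof}[Proof of Corollary~\ref{loc}]
For finite $W\subset\Z^d$, let $G_W(x,y;E)$ be the kernel of the inverse of
$\DeltaD+\kappa^{-1}(\xi-E)$ in $W$, with zero boundary values. We use two facts
from \cite{ASFH01}, valid for potentials with a bounded density. The first is the
a priori bound $\langle|G_W(x,y;E)|^s\rangle\le C_s\kappa^s$ for $0<s<1$. The
second is the finite-volume criterion, whose prefactor is polynomial in $\kappa$
and in the size of the box. It provides $p=p(d)$ such that, if $\ell\ge\kappa$ is
large and
\begin{equation}\label{criterion}
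\max_{W\subset Q_\ell}\,\max_{|y|=\ell}\,
\bigl\langle|G_W(0,y;E)|^{1/2}\bigr\rangle\le\ell^{-p}
\end{equation}
for all $E$ in an interval, then the spectrum in this interval is almost surely
pure point with exponentially decaying eigenfunctions.

Let $\ell=\lceil e^{\delta N}\rceil$ with $0<\delta<\tau_*/4$, and apply
Lemma~\ref{edge} with $\tau=\tau_*/2$ and $L=4\ell$. Outside an event of
probability $e^{-c_0N}$, with $c_0$ independent of $\delta$, we have
\[
\lambdaD(W)\le\lambda_L\le E_\kappa+\kappa^3\ell^{-2}\qquad
\text{for all }W\subset Q_\ell .
\]
For $E\ge E_\kappa+\ell^{-1/2}$, the Combes-Thomas estimate then bounds
$|G_W(0,y;E)|$ by $C\kappa\sqrt\ell\,e^{-c\sqrt\ell/\kappa}$ when $|y|=\ell$. By
H\"older's inequality and the a priori bound with $s=\frac34$, the exceptional
event contributes at most $C\sqrt\kappa\,e^{-c_0N/3}$ to \eqref{criterion}. So
\eqref{criterion} holds once $\delta<c_0/(3p)$, and the claim follows with
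$c=\delta/2$.
\end{proof}

\end{document}
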